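# The algorithmic threshold of mean-field spin glasses is a query-complexity barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** Efficient algorithms optimize mixed $p$-spin Hamiltonians up to an explicit energy $\mathsf{ALG}$, which is conjectured to be the best possible. Hardness at this exact value was known for algorithms that depend stably on the disorder, such as gradient methods and Langevin dynamics run for bounded time. We prove it for arbitrary adaptive query algorithms, with no stability assumption and no limit on computation. Exceeding $\mathsf{ALG}$ requires $\Omega(N^3)$ linear measurements of the disorder on the sphere, and $\Omega(N^2)$ on the cube. The exponent 3 is optimal for the spherical 3-spin model. Consequently, Langevin dynamics does not surpass $\mathsf{ALG}$ before time $cN^2$, and simulated annealing does not surpass it in $cN^2$ steps.

## 1. Introduction

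### 1.1 The problem

Fix $h\ge0$ and a nonzero polynomial $\xi(q)=\sum_{p=2}^P\gamma_p^2q^p$. Let $G=(G_p)$ be a standard Gaussian vector in $\mathcal H=\bigoplus_{p=2}^P(\mathbb R^N)^{\otimes p}$. We wish to maximize
$$H_N(\sigma)=h\sum_i\sigma_i+\sum_p\gamma_pN^{-(p-1)/2}\langle G_p,\sigma^{\otimes p}\rangle$$
over the sphere $\{|\sigma|^2=N\}$ or the cube $\{\pm1\}^N$. The thresholds are as follows [AMS, HS1].

On the sphere, $\mathsf{ALG}=\sqrt{h^2+\xi'(1)}$ if $h^2+\xi'(1)\ge\xi''(1)$. Otherwise,
$$\mathsf{ALG}=q_*\sqrt{\xi''(q_*)}+\int_{q_*}^1\sqrt{\xi''(q)}\,dq,$$
where $q_*\in[0,1)$ solves $h^2+\xi'(q_*)=q_*\xi''(q_*)$.

On the cube, for a step function $\zeta:[0,1)\to[0,\infty)$, let $\Phi_\zeta$ be the Cole–Hopf solution of
$$\partial_q\Phi+\tfrac12\xi''(q)\big(\partial_x^2\Phi+\zeta(q)(\partial_x\Phi)^2\big)=0,\qquad\Phi(1,x)=|x|.$$
Then
$$\mathsf{ALG}=\inf_\zeta\Big\{\Phi_\zeta(0,h)-\tfrac12\int_0^1q\,\xi''(q)\zeta(q)\,dq\Big\}.$$
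The function $\zeta$ need not be monotone. The cited papers use a larger function space, which gives the same infimum by density and continuity.

These energies are attained by efficient algorithms [Su, M, AMS, Se1], on the cube provided the extended variational problem has a minimizer. For many models they lie strictly below the limiting maximum $\mathsf{OPT}$ of $H_N/N$.

### 1.2 Best previous results

Huang and Sellke proved that Lipschitz algorithms, and more generally overlap-concentrated ones, cannot exceed $\mathsf{ALG}$. They treated even mixtures in [HS1] and general spherical mixtures in [HS2]. This covers gradient methods and Langevin dynamics on dimension-free time scales. The Lipschitz bounds for these dynamics grow exponentially in time, so this route does not go beyond times of order $\log N$.

Sellke [Se2] extended hardness at $\mathsf{ALG}$ to constant-degree polynomials for pure spherical models. Higher-degree polynomials are known to fail near $\mathsf{OPT}$ in certain models [GJW, HS3], but these results do not locate the threshold. The recent sharp thresholds for related problems [HSS, MS] also concern Lipschitz algorithms.

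For unrestricted query algorithms, Addario-Berry and Maillard [ABM] found a sharp threshold in the continuous random energy model, a hierarchical toy model for $H_N$. To my knowledge, no such result was known for $H_N$ itself. It was open whether gradient ascent or Langevin dynamics can beat $\mathsf{ALG}$ in time $N^a$, for any $a>0$.

### 1.3 New results

A **query algorithm** runs for an arbitrary finite number $n$ of steps. At step $t$ it chooses $a_t\in\mathcal H$ and $s_t\ge0$, as measurable functions of the earlier answers and an independent random seed. It receives
$$\langle a_t,G\rangle+s_t\omega_t,$$
where the $\omega_t$ are independent standard normals. The **cost** of the query is $|a_t|^2/(|a_t|^2+s_t^2)$, with $0/0=0$. Finally, the algorithm outputs a configuration $\hat\sigma$.

An exact evaluation of $H_N$ at any point, or of any coupling, costs at most $1$. A gradient costs at most $N$, and a Hessian at most $N^2$.

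**Theorem 1.** For every $\xi,h$ and $\varepsilon>0$ there is $c>0$ such that, for all $N\ge1/c$,
$$\mathbb P\big(H_N(\hat\sigma)/N\ge\mathsf{ALG}+\varepsilon\big)\le e^{-cN}$$
holds

* **(a)** on the sphere, for every query algorithm of total cost at most $cN^3$;
* **(b)** on the cube, for every query algorithm of total cost at most $cN^2$.

Odd interactions are allowed in both parts.

**Corollary 2.** After decreasing $c$, each of the following processes, started independently of $G$, visits $\{H_N/N\ge\mathsf{ALG}+\varepsilon\}$ with probability at most $e^{-cN}$.

1. Any method on the sphere using at most $cN^2$ evaluations of $(H_N,\nabla H_N)$, or at most $cN$ evaluations of $(H_N,\nabla H_N,\nabla^2H_N)$. Here the visited points are the evaluation points on the sphere and the output.
2. Glauber or Metropolis dynamics on the cube, with any temperature schedule, run for $cN^2$ updates.
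3. Spherical Langevin dynamics
$$d\sigma_t=(I-\sigma_t\sigma_t^\top/N)\circ\big(\beta_t\nabla H_N(\sigma_t)\,dt+dB_t\big)$$
on $[0,T]$, for any deterministic schedule with $\int_0^T(1+\beta_t^2)\,dt\le cN^2$.

**Sharpness.** Take $h=0$. The algorithm of [AMS] reaches $\mathsf{ALG}-\varepsilon$ on the sphere with $O_\varepsilon(1)$ gradient evaluations. Thus $\mathsf{ALG}$ is exactly the best energy attainable with any budget $N\ll Q\ll N^3$. The same holds on the cube for $N\ll Q\ll N^2$, under the minimizer hypothesis of [AMS].

For the spherical pure 3-spin model, $\mathsf{ALG}=2\sqrt{2/3}<\mathsf{OPT}$ (see [Se2]), and $N^3$ queries reveal the whole input. Every energy in $(\mathsf{ALG},\mathsf{OPT})$ therefore has query complexity $\Theta(N^3)$, while every energy below $\mathsf{ALG}$ has query complexity $O(N)$.

Theorem 1 does not rule out all polynomial-time algorithms, since these may read the whole input. I do not know whether the exponent in (b) is optimal.

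### 1.4 Method and credit

The starting point is an idea of Arnese and Hu [AH], who use it to prove propagation of chaos. They regard a trajectory as an observation of the disorder, compute the Gaussian posterior, and rewrite the dynamics in terms of innovations. We apply this to an arbitrary algorithm. Its cost bounds the trace of the reduction in posterior covariance.

We then show that, given $o(N)$ bits of side information about the output, the part of $H_N$ that the algorithm has learned is effectively quadratic in case (a) and linear in case (b). Each resulting problem has value at most $\mathsf{ALG}$.

We also use adaptive Gaussian conditioning [B], Gaussian side information [E, EM], the tensor-power argument behind the Welch bound [W], Subag's uniform control of Hessian spectra [Su], and the control representation of the Parisi functional [AC, AMS].

## 2. Filtering the disorder

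Put $x=\sigma/\sqrt N$, $\mathbf h=hN^{-1/2}(1,\dots,1)$ and $\varphi(x)=(\gamma_px^{\otimes p})_p$. Then
$$F(x):=\frac{H_N(\sqrt Nx)}N=\langle\mathbf h,x\rangle+N^{-1/2}\langle G,\varphi(x)\rangle,\qquad\langle\varphi(x),\varphi(x')\rangle=\xi(\langle x,x'\rangle).$$
Write $\mathbb B_r$ for the ball of radius $r$ in $\mathbb R^N$. Constants $C$ depend only on $\xi,h$.

Suppose Theorem 1 fails for some $\varepsilon\le1$. After fixing the seeds, we obtain, along a sequence $N\to\infty$, deterministic algorithms that succeed with probability $e^{-o(N)}$. Their cost is at most $Q=o(N^3)$ in case (a), or $Q=o(N^2)$ in case (b). We will contradict this. All $o(\cdot)$ terms are deterministic and uniform over the objects considered.

Let $\mathbf G=(G,\omega)\in\mathcal H\oplus\mathbb R^n$, and let $\mathbf n_t$ be the standard basis of $\mathbb R^n$. Query $t$ reveals $\langle\mathbf G,b_t\rangle$, where $b_t=a_t+s_t\mathbf n_t$. We allow extra exact queries to be interleaved adaptively with those of the algorithm.

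For a subspace $W$ with orthogonal projection $\Pi_W$, define its *weight* by
$$\operatorname{wt}(W)=\operatorname{Tr}(\Pi_{\mathcal H}\Pi_W).$$
If $W$ is the span of the queries so far, this is the trace of the prior covariance of $G$ minus its posterior covariance. For $W\subset W'$ and $v\in\mathcal H$, Cauchy–Schwarz gives
$$|\Pi_{W'}v|^2\le|\Pi_Wv|^2+\big(\operatorname{wt}(W')-\operatorname{wt}(W)\big)|v|^2.\tag{1}$$

**Lemma 3.** Let $e_t$ be the Gram–Schmidt vectors of the queries, omitting dependent queries. Let $\Pi$ be the projection onto their span at a stopping time, and let $\mathbf G'$ be an independent copy of $\mathbf G$.

1. Given the past, $e_t$ is determined and $g_t=\langle\mathbf G,e_t\rangle$ is standard normal.
2. The vector $(I-\Pi)\mathbf G+\Pi\mathbf G'$ is standard Gaussian and independent of the history at the stopping time.
3. For deterministic $v$, we have $\mathbb P(|\langle\Pi\mathbf G,v\rangle|\ge a,\ |\Pi v|\le b)\le2e^{-a^2/2b^2}$. The same holds with $\mathbf G'$ in place of $\mathbf G$.
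4. Each query increases the weight by at most its cost.

*Proof.* By induction, conditionally on the history, the component of $\mathbf G$ orthogonal to the queries is standard Gaussian on that complement. This gives 1 and 2.

The martingale $\sum_tg_t\langle e_t,v\rangle$ has conditionally Gaussian increments and predictable variation $|\Pi v|^2$. Its exponential martingale gives 3. For $\mathbf G'$, condition on $\Pi$.

For 4, let $W$ be the previous span and $a'=(I-\Pi_W)a_t$. The vector $\mathbf n_t$ is orthogonal to both $W$ and $\mathcal H$. The new Gram–Schmidt vector $e$ is proportional to $a'+s_t\mathbf n_t$, so $|\Pi_{\mathcal H}e|^2\le|a'|^2/(|a'|^2+s_t^2)$. This is at most the cost. ∎

## 3. The sphere

We will construct a path from $0$ to the output with boundedly many nearly orthogonal steps. When each step is chosen, almost nothing is known about the third- and higher-order Taylor terms along it.

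Let
$$R_m(a)=\varphi(m+a)-\varphi(m)-D\varphi(m)a-\tfrac12D^2\varphi(m)[a,a]=\sum_{k=3}^PA_k(m)\,a^{\otimes k}.$$
For $m\in\mathbb B_1$, the linear maps $A_k(m)$ have operator norm at most $C$. Also, $R_m(a)$ is $C$-Lipschitz in $(m,a)\in\mathbb B_1\times\mathbb B_8$.

For a finite set $\mathcal L$ of unit vectors, put $\|a\|_{\mathcal L}=\max_{v\in\mathcal L}|\langle v,a\rangle|$, with $\|a\|_\emptyset=0$.

### 3.1 Covering lemmas

Call a probability measure $\nu$ *$\lambda$-centered at $m$* if
$$\mathbb E_{x\sim\nu}\,e^{\langle v,x-m\rangle}\le e^{|v|^2/2\lambda}\quad\text{for all }v.$$

**Lemma 4.** Let $X\subset\mathbb B_4$ be finite. Suppose that sets $X_m\subset X$, indexed by $m\in\operatorname{conv}X$, satisfy $\nu(X_m)\ge1/2$ whenever $\nu$ is a probability measure on $X$ that is $\lambda$-centered at $m$. Then at most $1+2e^{8\lambda}\log|X|$ of these sets cover $X$.

*Proof.* For nonempty $Y\subset X$, let $m$ maximize
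$$f(m)=\sum_{x\in Y}e^{-\lambda|x-m|^2/2}$$
over $\mathbb R^N$. Put $\nu(x)=e^{-\lambda|x-m|^2/2}/f(m)$ on $Y$. The inequality $f(m+v/\lambda)\le f(m)$ says exactly that $\nu$ is $\lambda$-centered at $m$. In particular $\nu$ has mean $m$, so $m\in\operatorname{conv}X$.

Since $f(m)\ge f(0)\ge e^{-8\lambda}|Y|$, we have $\nu(x)\le e^{8\lambda}/|Y|$. Hence $|X_m\cap Y|\ge\frac12e^{-8\lambda}|Y|$. Start with $Y=X$, remove $X_m$, and repeat. ∎

The centers produced belong to a fixed finite family indexed by $Y$, so the lists below can be chosen measurably.

**Lemma 5.** Let $Q'=o(N^3)$. For each $m\in\mathbb B_1$ and each $W$ with $\operatorname{wt}(W)\le Q'$, there is a set $\mathcal L(W,m)$ of $e^{o(N)}$ unit vectors such that
$$|\Pi_WR_m(a)|\le C\|a\|_{\mathcal L(W,m)}+o(1)\qquad\text{for all }a\in\mathbb B_4.$$

*Proof.* Choose $\lambda\to\infty$ with $\lambda=o(N)$ and $Q'=o(\lambda^3)$. Let $X$ be a $1/N$-net of $\mathbb B_4$ of size at most $(9N)^N$.

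Suppose $\nu$ is $\lambda$-centered at $y$. Let $u,u'$ be independent copies of $a-y$, where $a\sim\nu$. Conditioning on $u'$ and using $|u'|\le8$ gives
$$\big\|\mathbb E\,u^{\otimes k}(u^{\otimes k})^\top\big\|_{\rm HS}^2=\mathbb E\langle u,u'\rangle^{2k}\le C\lambda^{-k}.$$
Moreover, $\|A_k^\top\Pi_WA_k\|_{\rm HS}\le C\|\Pi_{\mathcal H}\Pi_W\Pi_{\mathcal H}\|_{\rm HS}\le C\sqrt{Q'}$. Since only $k\ge3$ occurs, Cauchy–Schwarz yields
$$\mathbb E|\Pi_WR_m(u)|^2\le C\sqrt{Q'/\lambda^3}=o(1).$$
Also $\mathbb E\langle u,y\rangle^2\le|y|^2/\lambda$. For a suitable $\kappa=o(1)$, Lemma 4 therefore applies to
$$X_y=\{a\in X:\ |\Pi_WR_m(a-y)|\le\kappa,\ \ |\langle a-y,y\rangle|\le\kappa|y|\}.$$

Let $\mathcal L$ consist of the vectors $y/|y|$ for the nonzero centers in the cover. If $a\in X_y$ for a center $y$ of the cover, then $|y|\le\|a\|_{\mathcal L}+\kappa$ and $|\Pi_WR_m(a)|\le\kappa+C|y|$. Lipschitz continuity extends the bound from $X$ to $\mathbb B_4$. ∎

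Fix a $1/N$-net $X_*$ of the unit sphere, of size at most $(3N)^N$.

**Lemma 6.** Let $2\le\ell=o(N)$. Assign to every $m\in\mathbb B_1$ a set $\mathcal T(m)$ of at most $e^\ell$ unit vectors. There is a list of $e^{o(N)}$ points of $\mathbb B_1$ such that every $x\in X_*$ satisfies $\|x-m\|_{\mathcal T(m)}=o(1)$ for some $m$ in the list.

*Proof.* Apply Lemma 4 with $\lambda=\sqrt{\ell N}$ and
$$X_m=\{x\in X_*:\|x-m\|_{\mathcal T(m)}\le2(\ell/N)^{1/4}\}.$$
If $\nu$ is $\lambda$-centered at $m$, a union bound gives $\nu(X_m^c)\le2e^{\ell-2\ell}\le1/2$. ∎

### 3.2 Gaussian estimates

Call $A\in\mathcal H$ *tame* if $|\langle A_p,v_1\otimes\cdots\otimes v_p\rangle|\le C\sqrt N$ for all $p$ and all unit vectors $v_i$. By the usual net argument, a standard Gaussian is tame with probability at least $1-e^{-N}$, for suitable $C$.

For tame $A$, the functions $N^{-1/2}\langle A,\varphi(x)\rangle$ and $N^{-1/2}\langle A,R_m(a)\rangle$ have all derivatives bounded by $C$, as multilinear forms, on the balls we use. The second function is bounded by $C|a|^3$.

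Let $d_{\rm BL}$ be the distance between measures defined by 1-Lipschitz test functions bounded by $1$. Given a sequence $\kappa_N\to0$, call a symmetric matrix $S$ *$m$-typical* if $\|S\|\le C$ and its spectral distribution is within $\kappa_N$, in $d_{\rm BL}$, of the semicircle law of variance $\xi''(|m|^2)$.

**Lemma 7** (compare [Su]). For a suitable $\kappa_N\to0$, with probability at least $1-2e^{-N}$, $G$ is tame and $\nabla^2F(m)$ is $m$-typical for every $m\in\mathbb B_1$.

*Proof.* On a hyperplane orthogonal to $m$, the Hessian is a GOE matrix with off-diagonal variance $\xi''(|m|^2)/N$. By Wigner's theorem and interlacing, the expected distance is $o(1)$, uniformly in $m$.

By the Hoffman–Wielandt inequality, the distance is a $C/N$-Lipschitz function of $G$. It exceeds its mean by $N^{-1/4}$ with probability at most $e^{-N^{3/2}/C}$. Take a union bound over a $1/N$-net of $\mathbb B_1$, and extend to all $m$ by tameness. ∎

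Let $O(S)$ be the span of the top $\lceil\sqrt{\kappa_N}N\rceil$ eigenvectors of $S$. If $S$ is $m$-typical, its eigenvalues on $O(S)^\perp$ are at most $2\sqrt{\xi''(|m|^2)}+\sqrt{\kappa_N}$.

For a polynomial $\rho$, write
$$J\rho(d,w)=\rho(d)+\langle\nabla\rho(d),w\rangle+\tfrac12\langle w,\nabla^2\rho(d)w\rangle.$$
Also put $\Gamma(q,q')=\int_q^{q'}(\xi''(t)-\xi''(q))\,dt$.

**Lemma 8.** Fix $\eta>0$. Let $m\in\mathbb B_1$, $d\in\mathbb B_2\cap m^\perp$, $q=|m|^2$ and $q'=q+|d|^2$. Let $S$ be $m$-typical, and let $\sqrt{\xi''(q)}+\varepsilon\le r\le C$. All these objects are deterministic. Put $\tilde\rho=N^{-1/2}\langle\tilde G,R_m(\cdot)\rangle$, with $\tilde G$ standard Gaussian.

For large $N$, with probability at least $1-e^{-c'N}$, every $w\in\mathbb B_2$ orthogonal to $O(S)$, $m$ and $d$ satisfies
$$\tfrac12\langle w,Sw\rangle+J\tilde\rho(d,w)\le\frac{r|w|^2}2+\frac{\xi''(q')|w|^2+\Gamma(q,q')}{2r}+\eta.\tag{2}$$
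Here $c'>0$ depends only on $\xi,h,\varepsilon,\eta$. With the same probability bound, every $w\in\mathbb B_1$ satisfies
$$\langle\mathbf h,w\rangle+\tfrac12\langle w,\nabla^2F(0)w\rangle\le|w|\sqrt{h^2+\xi''(0)|w|^2}+\eta.\tag{3}$$

*Proof.* For $a,a'\perp m$ we have $\langle R_m(a),R_m(a')\rangle=\chi(\langle a,a'\rangle)$, where
$$\chi(t)=\xi(q+t)-\xi(q)-\xi'(q)t-\tfrac12\xi''(q)t^2.$$
Hence $Y(w)=J\tilde\rho(d,w)$ has covariance
$$N^{-1}\Big(\chi(|d|^2)+\chi'(|d|^2)\langle w,w'\rangle+\tfrac12\chi''(|d|^2)\langle w,w'\rangle^2\Big).$$
On the shell $|w|^2=\Delta$, it follows that $\mathbb E(Y(w)-Y(w'))^2\le b^2|w-w'|^2/N$, where
$$b^2=\Gamma(q,q')+(\xi''(q')-\xi''(q))\Delta.$$

We use the Sudakov–Fernique inequality [AT]: of two Gaussian processes with the same mean, the one with larger increment variances has the larger expected supremum. It allows us to replace $Y(w)$ by $b\langle g,w\rangle$, with $g\sim N(0,I/N)$.

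Set $z=r+\xi''(q)/r$. Then $z\ge2\sqrt{\xi''(q)}+\varepsilon^2/C$, and the integral of $(z-t)^{-1}$ against the semicircle law of variance $\xi''(q)$ equals $1/r$. Completing the square gives
$$\mathbb E\sup_{|w|^2=\Delta}\Big\{\tfrac12\langle w,Sw\rangle+Y(w)\Big\}\le\frac{z\Delta}2+\frac{b^2}{2N}\operatorname{Tr}\big(z-S|_{O(S)^\perp}\big)^{-1}=\frac{z\Delta}2+\frac{b^2}{2r}+o(1).$$
This is the main term of (2). The variances are at most $C/N$. Gaussian concentration, a union bound over radii in a $1/N$-grid, and tameness now give (2).

For (3), the same comparison replaces the quadratic term by $\sqrt{\xi''(0)\Delta}\,\langle g,w\rangle$. The expected supremum is then at most $\sqrt\Delta\sqrt{h^2+\xi''(0)\Delta}$. Conclude in the same way. ∎

### 3.3 An observer with short advice

Fix a small $\delta>0$ and put $L_0=\lceil2/\delta^2\rceil$. Let $x\in X_*$ be the net point nearest to the normalized output.

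Let $U_m\subset\mathcal H$ be the span of $\varphi(m)$ and its first and second partial derivatives. Revealing $G$ on $U_m$ determines $\nabla F(m)$ and $\nabla^2F(m)$. We use Lemma 5 with
$$Q'=Q+(L_0+2)(N+1)^2=o(N^3).$$

Call a query a *checkpoint* if it increases $\lfloor N\cdot(\text{cumulative cost of the algorithm})\rfloor$. There are at most $NQ$ checkpoints. Any run of queries containing no checkpoint has total cost less than $1/N$.

An observer watches the algorithm and makes extra queries, which the algorithm does not see. The observer maintains four objects:

* the span $W$ of all queries so far;
* a center $m_j$;
* a test set $\mathcal T_j$ of unit vectors;
* a set $\mathcal L$ of unit vectors, called the certificate.

Initially $m_0=0$, $\mathcal T_0=\mathcal L=\emptyset$, and the observer reveals $U_0$. Since $\Pi_{U_0}R_0=0$, the empty certificate satisfies the conclusion of Lemma 5.

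At a checkpoint, let $b$ be the pending query, which has been chosen but not yet answered. Put $S_j=\nabla^2F(m_j)$. For a candidate center $m\in\mathbb B_1$, define
$$V(m)=O(S_j)+\operatorname{span}\{m_j,\ m,\ \nabla F(m_j)+S_j(m-m_j)\}.$$
Let $\mathcal N(m)$ be a $1/2$-net of the unit sphere of $V(m)$, of size at most $5^{\dim V(m)}=e^{o(N)}$. Set
$$\mathcal T(m)=\mathcal T_j\cup\mathcal L\cup\mathcal L(W+\mathbb Rb,\,m_j)\cup\mathcal L(W+\mathbb Rb+U_m,\,m)\cup\mathcal N(m).$$
These sets are determined by the history. So is the list of centers that Lemma 6 assigns to them.

An *advice string* prescribes one of two actions at each checkpoint, with at most $L_0$ moves in total.

* **Stay.** Keep the current center.
* **Move.** Let $m_{j+1}$ be the entry of the list with a prescribed index. Set $\mathcal T_{j+1}=\mathcal T(m_{j+1})$, $V_{j+1}=V(m_{j+1})$ and $\Pi_j=\Pi_W$. Then reveal $U_{m_{j+1}}$.

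In either case $b$ is then answered. The certificate becomes $\mathcal L(W,m)$ for the updated space $W$ and the current center $m$.

When the algorithm stops, after $L$ moves, set $m_{L+1}=x$, $V_{L+1}=V(x)$ and $\Pi_L=\Pi_W$. Write
$$d_j=m_{j+1}-m_j\quad(0\le j\le L),\qquad d_{L+1}=0,\qquad q_j=|m_j|^2.$$

By Lemma 3, all spaces used have weight at most $Q'$. Each move adds $e^{o(N)}$ test vectors, with a bound depending only on $Q'$ and $\kappa_N$. Thus Lemma 6 applies with a single $\ell=o(N)$. Pad its lists to a common length. The number of advice strings is then at most $((NQ+1)e^{o(N)})^{L_0}=e^{o(N)}$.

**Lemma 9.** For large $N$ and every realization of $\mathbf G$, some advice string gives $0=q_0\le\dots\le q_{L+1}=1$ and, for $0\le j\le L$:

1. The projection of $d_j$ on $\mathbb Rm_j$ is $o(1)$. In particular, $q_{j+1}-q_j=|d_j|^2+o(1)$.
2. The projection of $d_{j+1}$ on $V_{j+1}$ is $o(1)$.
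3. $|\Pi_jR_{m_j}(d_j+sd_{j+1})|\le C_1\delta$ for all $|s|\le1$, where $C_1=C_1(\xi)$.

*Proof.* The point $x$ does not depend on the advice, so we may use it to choose the advice. Stay if $\|x-m_j\|_{\mathcal L(W+\mathbb Rb,m_j)}\le\delta$. Otherwise, move to an entry $m$ with $\|x-m\|_{\mathcal T(m)}=o(1)$. In both cases the new center $m$ and the new certificate satisfy
$$\|x-m\|_{\mathcal L}\le\delta.\tag{4}$$

The test sets are nested, so
$$\|x-m_i\|_{\mathcal T_j}=o(1)\quad\text{and}\quad\|d_i\|_{\mathcal T_j}=o(1)\qquad(i\ge j).$$
They contain the nets $\mathcal N(m_j)$, which gives 1 and 2. (Property 1 for $j=0$ and property 2 for $j=L$ are trivial.)

At a move, some $v\in\mathcal T_{j+1}$ has $|\langle v,x-m_j\rangle|>\delta$. Hence $|d_j|\ge\delta-o(1)$, and $q_{j+1}-q_j\ge\delta^2-o(1)$. Thus the $q_j$ increase, and the limit of $L_0$ moves is never reached.

For 3, let $\mathcal L$ be the certificate in force when $\Pi_j$ is recorded. If $j<L$, then $\mathcal L\subset\mathcal T_{j+1}$. If $j=L$, then $d_j=x-m_j$ and $d_{j+1}=0$. In both cases (4) gives $\|d_j+sd_{j+1}\|_{\mathcal L}\le\delta+o(1)$. The weight has grown by less than $1/N$ since $\mathcal L$ was computed. Apply Lemma 5 and (1). ∎

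### 3.4 Proof of Theorem 1(a)

Put $r(q)=\varepsilon+\sqrt{h^2+\xi'(1)}$ if $h^2+\xi'(1)\ge\xi''(1)$. Otherwise, put $r(q)=\varepsilon+\sqrt{\xi''(\max(q,q_*))}$. Then $r$ is nondecreasing, $r\ge\varepsilon+\sqrt{\xi''}$, and substitution gives
$$\frac{h^2}{2r(0)}+\frac12\int_0^1\Big(r(q)+\frac{\xi''(q)}{r(q)}\Big)dq\le\mathsf{ALG}+\frac\varepsilon2.\tag{5}$$

**Estimates for fixed advice.** Fix an advice string and an index $j\le L_0$. The following conditions are imposed only when $j\le L$.

Let $\tilde G_j$ be the $\mathcal H$-component of $(I-\Pi_j)\mathbf G+\Pi_j\mathbf G'$, and put
$$\rho_j=N^{-1/2}\langle G,R_{m_j}(\cdot)\rangle,\qquad\tilde\rho_j=N^{-1/2}\langle\tilde G_j,R_{m_j}(\cdot)\rangle.$$
The projection $\Pi_j$ is recorded at a stopping time, and the history at that time determines $m_j$, $m_{j+1}$ and $S_j$. By Lemma 3, $\tilde G_j$ is standard Gaussian and independent of that history. Each of the following therefore fails with probability $e^{-\Omega(N)}$, uniformly in the advice.

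* **(E1)** $\tilde G_j$ is tame.
* **(E2)** If $S_j$ is $m_j$-typical, then (2) holds for $m=m_j$, $S=S_j$, $\tilde\rho=\tilde\rho_j$, $r=r(\max(q_j,q_{j+1}))$, and $d$ the projection of $d_j$ on $m_j^\perp$.
* **(E3)** If $G$ and $\tilde G_j$ are tame, then $|\rho_j(a)-\tilde\rho_j(a)|\le C\sqrt\delta$ for every $a\in\mathbb B_4$ with $|\Pi_jR_{m_j}(a)|\le C_1\delta$.

Only (E3) needs further proof. We have
$$\rho_j(a)-\tilde\rho_j(a)=N^{-1/2}\langle\Pi_j(\mathbf G-\mathbf G'),R_{m_j}(a)\rangle.$$
Take a deterministic $\delta$-net of pairs $(m,a)\in\mathbb B_1\times\mathbb B_4$, of size at most $(C/\delta)^{2N}$. For each pair, Lemma 3 gives
$$\mathbb P\Big(|\Pi_jR_m(a)|\le C\delta,\ \ |\langle\Pi_j(\mathbf G-\mathbf G'),R_m(a)\rangle|\ge2\sqrt{\delta N}\Big)\le4e^{-N/(2C^2\delta)}.$$
For small $\delta$, the union bound over the net is at most $e^{-N}$. Lipschitz continuity extends the estimate to all pairs, proving (E3).

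There are only $e^{o(N)}$ advice strings. With probability $1-e^{-\Omega(N)}$, the events (E1)–(E3) hold for all of them, together with (3) and the event of Lemma 7. Work on this event, and use the advice of Lemma 9.

**Summing along the path.** Taylor's formula gives
$$F(x)=\sum_{j=0}^L\Big(\langle\nabla F(m_j),d_j\rangle+\tfrac12\langle d_j,S_jd_j\rangle+\rho_j(d_j)\Big).$$
Substitute $\nabla F(m_{j+1})=\nabla F(m_j)+S_jd_j+\nabla\rho_j(d_j)$ and $S_{j+1}=S_j+\nabla^2\rho_j(d_j)$. By Lemma 9(2), $\langle\nabla F(m_j)+S_jd_j,d_{j+1}\rangle=o(1)$. Therefore
$$F(x)=\langle\mathbf h,d_0\rangle+\tfrac12\langle d_0,S_0d_0\rangle+\sum_{j=0}^L\Big(\tfrac12\langle d_{j+1},S_jd_{j+1}\rangle+J\rho_j(d_j,d_{j+1})\Big)+o(1).\tag{6}$$

Next we replace $\rho_j$ by $\tilde\rho_j$. The polynomial $f(s)=(\rho_j-\tilde\rho_j)(d_j+sd_{j+1})$ has degree at most $P$. By Lemma 9(3), (E3) and tameness,
$$\sup_{|s|\le1}|f(s)|\le C\min\{\sqrt\delta,\ (|d_j|+|d_{j+1}|)^3\}\le C\delta^{1/6}(|d_j|^2+|d_{j+1}|^2).$$
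By equivalence of norms on polynomials of bounded degree, $|f(0)+f'(0)+f''(0)/2|$ obeys the same bound. Since $\sum_j|d_j|^2=1+o(1)$, the replacement changes (6) by at most $C\delta^{1/6}$.

Project $d_j$ on $m_j^\perp$ and $d_{j+1}$ on $V_{j+1}^\perp$ in the $j$th summand. This changes it by $o(1)$. Apply (E2), and apply (3) with the arithmetic–geometric mean inequality. With $r_j=r(q_j)$, we obtain
$$F(x)\le\frac{h^2}{2r_0}+\frac12\sum_{j=0}^L\int_{q_j}^{q_{j+1}}\Big(r_j+\frac{\xi''(q_j)}{r_j}+\frac{\xi''(q)-\xi''(q_j)}{r_{j+1}}\Big)dq+C\delta^{1/6}+(L_0+2)\eta+o(1).$$
The map $t\mapsto t+\xi''(q_j)/t$ increases for $t\ge\sqrt{\xi''(q_j)}$, and $r_j\le r(q)\le r_{j+1}$. So the integrand is at most $r(q)+\xi''(q)/r(q)$. By (5),
$$F(x)\le\mathsf{ALG}+\varepsilon/2+C\delta^{1/6}+(L_0+2)\eta+o(1).$$

Rounding the output to $x$ changed $F$ by $O(1/N)$. Choose $\delta$ and then $\eta$ small. The algorithm then succeeds with probability $e^{-\Omega(N)}$, a contradiction. ∎

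## 4. The cube

### 4.1 Innovations and side information

Now $Q=o(N^2)$. Let $\sigma$ be the output and $x=\sigma/\sqrt N$. Append the exact query $\varphi(x)$, increasing $Q$ by one. Replace any linearly dependent query, whose answer is already known, by a pure-noise query of cost zero.

By Lemma 3, the algorithm is a function of independent standard normals $g_1,\dots,g_n$, and
$$F(x)=\langle\mathbf h,x\rangle+N^{-1/2}\sum_tg_tf_t(x),\qquad f_t(\cdot)=\langle e_t,\varphi(\cdot)\rangle.\tag{7}$$
The polynomial $f_t$ is determined by $g_1,\dots,g_{t-1}$. Realize $g_t=B_t-B_{t-1}$ for a Brownian motion $B$ on $[0,n]$.

For $m\in\mathbb B_1$, Bessel's inequality gives
$$\sum_tf_t(m)^2\le C,\qquad\sum_t\nabla f_t(m)\nabla f_t(m)^\top\preceq CI,\qquad\sum_t(\partial_if_t(m))^2\le\xi'(|m|^2)+Cm_i^2.\tag{8}$$
Since $\sum_t|\Pi_{\mathcal H}e_t|^2\le Q$, we also have
$$\sum_t\|\nabla^kf_t(m)\|_{\rm HS}^2\le CQ\quad\text{for all }k.\tag{9}$$
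Furthermore, there are predictable matrices $M_t\succeq0$ such that, for $m,m'\in\mathbb B_1$,
$$|\nabla f_t(m)-\nabla f_t(m')|^2\le\langle m-m',M_t(m-m')\rangle,\qquad\sum_t\operatorname{Tr}M_t\le CQ.\tag{10}$$
To see this, write $f_t(m)=\sum_p\langle T_p,m^{\otimes p}\rangle$ with $T_p$ symmetric. Telescoping bounds the left side of (10) by $C\sum_p\|T_p[m-m']\|_{\rm HS}^2$, where $T_p[\cdot]$ is contraction in one slot. This quadratic form has trace at most $C|\Pi_{\mathcal H}e_t|^2$.

Let $\mathcal S$ be the success event, which is a function of $B$ by (7). Choose $\theta\to0$ so slowly that $\lambda=\theta^2N$ satisfies
$$\lambda\ge1,\qquad Q\le\lambda^2,\qquad\mathbb P(\mathcal S)\ge e^{-\lambda}.$$

Define two laws for $(B,y,y')$.

* Under $\mathbb P$, the vectors $y,y'$ are $N(0,I/\lambda)$, independent of each other and of $B$.
* Under $\mathbb Q$, $B$ is conditioned on $\mathcal S$, and $y=x+z$, $y'=x+z'$. Here $z,z'$ are $N(0,I/\lambda)$, independent of each other and of $B$.

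The chain rule gives $\mathrm{KL}(\mathbb Q\|\mathbb P)\le2\lambda$. **In the rest of this section, $\mathbb E$ denotes expectation under $\mathbb Q$.** We have $\mathbb EF(x)\ge\mathsf{ALG}+\varepsilon$.

Let $\mathcal G_s$ be the augmented filtration generated by $y$ and $B_{[0,s]}$, and put $m_s=\mathbb E[x\mid\mathcal G_s]$. By Bayes' formula, $m_s$ is a ratio of Brownian $\mathbb P$-martingales, so it is continuous. It satisfies $m_n=x$ and $m_{s,i}^2\le1/N$.

Conditional means minimize quadratic loss. Hence, for a stopping time $\tau$ and a $\mathcal G_\tau$-measurable $M\succeq0$, comparison with the estimator $y$ gives
$$\mathbb E\langle x-m_\tau,M(x-m_\tau)\rangle\le\mathbb E\langle z,Mz\rangle.$$
Put $u_t=\nabla f_t(x)$ and $\tilde u_t=\nabla f_t(m_{t-1})$. The matrix $\sum_{t\le\lceil\tau\rceil}M_t$ is $\mathcal G_\tau$-measurable, and $\mathbb E\langle z,\sum_tM_tz\rangle\le CQ/\lambda\le C\theta N$. Therefore (10) gives
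$$\mathbb E\sum_t|u_t-\tilde u_t|^2\le C\theta N,\qquad\mathbb E\sum_{t\le\lceil\tau\rceil}|u_t-\nabla f_t(m_\tau)|^2\le C\theta N.\tag{11}$$

### 4.2 Linearizing the energy

We need a predictable approximation to $u_t$ whose accumulated covariance is controlled in operator norm. We use a Kalman gain of the form appearing in [AH]:
$$\Sigma_t=\Big(I+\theta\sum_{s\le t}\tilde u_s\tilde u_s^\top\Big)^{-1},\qquad k_t=\Sigma_t\tilde u_t.$$

**Lemma 10.** We have $\sum_tk_tk_t^\top\preceq\theta^{-1}I$ and $\mathbb E\sum_t|u_t-k_t|^2\le C\theta N$.

*Proof.* The Sherman–Morrison formula gives $\Sigma_{t-1}-\Sigma_t\succeq\theta k_tk_t^\top$. Summing proves the first claim.

Since $(I-\Sigma_t)^2\preceq I-\Sigma_n\preceq I$, (8) gives
$$\sum_t|\tilde u_t-k_t|^2\le\sum_t\langle\tilde u_t,(I-\Sigma_n)\tilde u_t\rangle\le2\sum_t|\tilde u_t-u_t|^2+C\operatorname{Tr}(I-\Sigma_n).$$
Finally, $\operatorname{Tr}(I-\Sigma_n)\le\theta\sum_t|\tilde u_t|^2$, which has expectation at most $C\theta N$ by (8) and (11). ∎

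We use Girsanov's theorem under finite entropy, due to Föllmer (see [L]). It provides a progressive drift $b$ such that $\tilde B_s=B_s-\int_0^sb_r\,dr$ is a $(\mathbb Q,\mathcal G)$-Brownian motion and
$$\mathbb E\int_0^nb_r^2\,dr\le2\,\mathrm{KL}(\mathbb Q\|\mathbb P)\le4\lambda.$$
Define the $\mathbb R^N$-valued martingale $Z_s=\int_0^sk_{\lceil r\rceil}\,d\tilde B_r$.

**Lemma 11.** $\displaystyle\mathbb EF(x)\le\frac1N\sum_i\mathbb E\big[\sigma_i(h+Z_n^i)\big]+C\sqrt\theta$.

*Proof.* Let $\rho_t(\cdot)=f_t(\cdot)-\langle k_t,\cdot\rangle$. Let $\hat\rho_t=e^{-\Delta/2\lambda}\rho_t$, where $\Delta$ is the Laplacian and the exponential series is finite.

The noise $z'$ is independent of $(B,y)$. The Hermite expansion therefore gives
$$\mathbb E_{z'}\hat\rho_t(y')=\rho_t(x),\qquad\mathbb E_{z'}\hat\rho_t(y')^2=\sum_{j\ge0}\frac{\|\nabla^j\rho_t(x)\|_{\rm HS}^2}{j!\,\lambda^j}.$$
By (8), (9) and Lemma 10,
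$$\mathbb E\sum_t\hat\rho_t(y')^2\le C+\frac2\theta+\frac{C\theta N}\lambda+\frac{CQ}{\lambda^2}\le\frac C\theta.$$

The variable $\hat\rho_t(y')$ is a function of $y,y'$ and $B_{[0,t-1]}$. So, for every $s>0$,
$$\mathbb E_{\mathbb P}\exp\Big(s\sum_tg_t\hat\rho_t(y')-\frac{s^2}2\sum_t\hat\rho_t(y')^2\Big)=1.$$
The entropy inequality $\mathbb E_{\mathbb Q}X\le\mathrm{KL}(\mathbb Q\|\mathbb P)+\log\mathbb E_{\mathbb P}e^X$, with $s=\sqrt{\lambda\theta}$, now gives
$$\mathbb E\sum_tg_t\rho_t(x)=\mathbb E\sum_tg_t\hat\rho_t(y')\le\frac{2\lambda}s+\frac{Cs}\theta\le C\sqrt{\theta N}.$$

The remaining term of (7) involves $\sum_tg_tk_t=Z_n+\int_0^nk_{\lceil r\rceil}b_r\,dr$. By Lemma 10, the last integral has expected squared norm at most $4\lambda/\theta=4\theta N$. Substitute these bounds into (7). ∎

### 4.3 Variance is limited by overlap

Let $V_s^i=\int_0^sk_{\lceil r\rceil,i}^2\,dr$ be the quadratic variation of $Z^i$. For $0<q<1$, put $\tau_q=\inf\{s:|m_s|^2\ge q\}$. Put $\tau_1=n$.

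**Lemma 12.** For each fixed $q\in(0,1]$, we have $\frac1N\sum_i\mathbb E\big(V^i_{\tau_q}-\xi'(q)\big)_+\to0$.

*Proof.* Write $\tau=\tau_q$. If $\tau=0$, then $V_\tau^i=0$. Otherwise $|m_\tau|^2=q$, and (8) gives
$$\sqrt{V_\tau^i}\le\sqrt{\xi'(q)+C/N}+\epsilon_i,\qquad\epsilon_i^2=\sum_{t\le\lceil\tau\rceil}\big(k_{t,i}-\partial_if_t(m_\tau)\big)^2.$$
By (11) and Lemma 10, $\frac1N\sum_i\mathbb E\epsilon_i^2\le C\theta$. ∎

### 4.4 Proof of Theorem 1(b)

Extend each $Z^i$ beyond time $n$ by an independent Brownian motion, enlarging the filtration accordingly. Define
$$T_i(q)=\inf\{s:V_s^i>\xi'(q)\},\qquad Y_q^i=Z^i_{T_i(q)},\qquad v_q^i=\mathbb E[\sigma_i\mid\mathcal G_{T_i(q)}].$$
By the Dambis–Dubins–Schwarz theorem, $Y^i$ is a continuous martingale in the filtration $(\mathcal G_{T_i(q)})_q$. It starts at $0$ and has quadratic variation $\xi'(q)$.

Fix $0<q'<q<1$. By Lemma 12 and strict monotonicity of $\xi'$,
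$$\frac1N\sum_i\mathbb Q\big(T_i(q)<\tau_{q'}\big)\to0.$$
Optional stopping gives
$$\mathbb E(v_q^i)^2\ge N\,\mathbb E\,m^2_{T_i(q)\wedge\tau_{q'},\,i}\ge N\,\mathbb E\,m^2_{\tau_{q'},\,i}-\mathbb Q\big(T_i(q)<\tau_{q'}\big).$$
Average over $i$, and let $N\to\infty$ and then $q'\uparrow q$. This yields
$$\liminf_N\frac1N\sum_i\mathbb E(v_q^i)^2\ge q.\tag{12}$$

Increments of $Z^i$ after time $n$ are uncorrelated with $\sigma_i$. Hence
$$\mathbb E\sigma_iZ_n^i\le\mathbb E\sigma_iY_1^i+\big(\mathbb E(V_n^i-\xi'(1))_+\big)^{1/2}.\tag{13}$$
By Lemma 12, the last term has average $o(1)$ over $i$.

Fix a nonnegative step function $\zeta$, and let
$$X_q^i=h+Y_q^i+\int_0^q\xi''(t)\zeta(t)v_t^i\,dt.$$
By Itô's formula and the PDE, $\Phi_\zeta(q,X_q^i)$ has drift
$$\xi''\zeta\,\big(v_q^i\,\partial_x\Phi_\zeta-\tfrac12(\partial_x\Phi_\zeta)^2\big)\le\tfrac12\xi''\zeta\,(v_q^i)^2.$$
The local martingale term is a martingale because $|\partial_x\Phi_\zeta|\le1$. The formula applies on each interval of constancy of $\zeta$ in $[0,1)$, and we pass to $q=1$ by continuity. Thus
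$$\mathbb E\sigma_iX_1^i\le\mathbb E|X_1^i|\le\Phi_\zeta(0,h)+\tfrac12\int_0^1\xi''\zeta\;\mathbb E(v_q^i)^2\,dq.$$
Since $\mathbb E\sigma_iv_q^i=\mathbb E(v_q^i)^2$, this rearranges to
$$\mathbb E\big[\sigma_i(h+Y_1^i)\big]\le\Phi_\zeta(0,h)-\tfrac12\int_0^1\xi''\zeta\;\mathbb E(v_q^i)^2\,dq.$$

Average over $i$. Lemma 11, (12), (13) and Fatou's lemma give
$$\limsup_N\mathbb EF(x)\le\Phi_\zeta(0,h)-\tfrac12\int_0^1q\,\xi''(q)\zeta(q)\,dq.$$
Taking the infimum over $\zeta$ contradicts $\mathbb EF(x)\ge\mathsf{ALG}+\varepsilon$. ∎

## 5. Proof of Corollary 2

For items 1 and 2, simulate the process, record its energies, and output the best point visited. A Glauber or Metropolis update needs one new evaluation of $H_N$. Theorem 1 applies directly.

For item 3, first fix a time $T'\le T$. Put
$$Y_t=\int_0^t\beta_s\nabla H_N(\sigma_s)\,ds+B_t.$$
The path $\sigma$ solves $d\sigma=(I-\sigma\sigma^\top/N)\circ dY$. It is therefore an adapted function of $(\sigma_0,Y)$ that does not involve $G$.

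Take a partition $(t_j)$ of $[0,T']$. Define an approximating process by freezing $\nabla H_N$ at its value at the current position at time $t_j$, throughout $[t_j,t_{j+1}]$. For fixed $G$ and $\sigma_0$, Girsanov's theorem shows that the relative entropy of the true law of $Y$ with respect to the approximating law is
$$\frac12\,\mathbb E\sum_j\int_{t_j}^{t_{j+1}}\beta_t^2\,|\nabla H_N(\sigma_t)-\nabla H_N(\sigma_{t_j})|^2\,dt.$$
This tends to zero with the mesh. By Pinsker's inequality and dominated convergence, the joint laws with $G$ converge in total variation.

The approximating process is a query algorithm. Put $b_j=\int_{t_j}^{t_{j+1}}\beta_t^2\,dt$. For this process,
$$\int_{t_j}^{t_{j+1}}\beta_t\,dY_t=b_j\nabla H_N(\sigma_{t_j})+\sqrt{b_j}\,\omega,\qquad\omega\sim N(0,I_N).$$
Given this vector, the rest of the path on that interval is generated by a Gaussian bridge independent of $G$. The vector amounts to $N$ noisy queries. Their total cost is at most
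$$b_j\sum_i|\partial_i\varphi(\sigma_{t_j}/\sqrt N)|^2=b_j\big(N\xi'(1)+\xi''(1)\big).$$
The overall cost is thus at most $CN\int_0^T\beta_t^2\,dt$, whatever the mesh. Theorem 1(a) applies, and its bound passes to the limit. So $\mathbb P(H_N(\sigma_{T'})/N\ge\mathsf{ALG}+\varepsilon/2)$ is exponentially small, uniformly in $T'$.

Finally, split $[0,T]$ into at most $N^4$ intervals, each with $\int(1+\beta_t^2)\,dt\le N^{-2}$, and take a union bound over the endpoints. If $G$ is tame, the drift moves $\sigma$ by $O(N^{-3/2})$ on each interval. Each coordinate of the martingale part moves by more than $N^{-1/4}$ with probability at most $2e^{-N^{3/2}/2}$. Outside an exponentially unlikely event, $H_N/N$ therefore varies by $o(1)$ on every interval. ∎
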